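\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\title[One-sided quasi-hyperbolicity implies $J=J^*$]{One-sided quasi-hyperbolicity implies $J=J^*$ for polynomial automorphisms of $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\cd}{{\cc^2}}
\newcommand{\fr}{\partial}
\newcommand{\inv}{^{-1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{step}{Step}
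\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
We show that saddle periodic points are dense in the Julia set of every polynomial automorphism of $\cd$ which is quasi-expanding or quasi-contracting. There is no restriction on the Jacobian. In particular the conclusion holds whenever the closure of the saddle points carries a dominated splitting.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism $f$ of $\cd$ with non-trivial dynamics has two Julia sets. The larger one, $J=J^+\cap J^-$, is the locus where normality fails for both the forward and the backward iterates. The smaller one, $J^*$, is the closure of the saddle periodic points. It is a long-standing problem to decide whether they are always equal. Bedford and Smillie \cite{bs1} proved equality when $J$ is a hyperbolic set, and Dujardin \cite{saddle} showed that it suffices for $J^*$ to be hyperbolic.

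We prove equality under a weaker assumption, which involves only one of the two families of invariant manifolds. Let $G^+$ be the forward Green function. For a saddle point $q$, let $\psi_q:\cc\to W^u(q)$ be a uniformization with $\psi_q(0)=q$ and $\max_{\abs{\zeta}\leq 1}G^+\circ\psi_q=1$. As in \cite{bs8}, $f$ is called {\em quasi-expanding} if the maps $\psi_q$ form a normal family, {\em quasi-contracting} if $f\inv$ is quasi-expanding, and {\em quasi-hyperbolic} if it is both. Quasi-expansion is the analogue of semi-hyperbolicity for polynomials in one variable. It is compatible with tangencies between stable and unstable manifolds.

\begin{mainthm}
Let $f$ be a polynomial automorphism of $\cd$ with non-trivial dynamics. If $f$ is quasi-expanding or quasi-contracting, then $J=J^*$.
\end{mainthm}

A dominated splitting on $J^*$ forces one of these two properties (Proposition \ref{prop:dominated}), so we obtain the following.

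\begin{cor}\label{cor:main}
If $f$ admits a dominated splitting on $J^*$, or if $f$ is quasi-hyperbolic, then $J=J^*$.
\end{cor}

The proof also extends the description of $J^-$ given in \cite{bs1} for hyperbolic maps.

\begin{thm}\label{thm:structure}
A quasi-expanding automorphism has finitely many attracting periodic points. Every other point of $J^-$ is backward asymptotic to a point of $J^*$, and lies with it on an entire curve contained in $J^-$.
\end{thm}

The closest earlier result is due to Guerini and Peters \cite{gp}. Building on an approach of Forn\ae ss \cite{fornaess}, they proved both cases of Corollary \ref{cor:main} for {\em substantially dissipative} maps, that is, when $\abs{\jac(f)}<d^{-2}$, where $d$ is the dynamical degree. Lyubich and Peters \cite{lp} obtained $J=J^*$ under the same bound when the dominated splitting exists on all of $J$. The method of \cite{saddle} allows any Jacobian, but it relies on shadowing and on local product structure, and so do indirectly the hyperbolicity criteria of Bedford and Dujardin \cite{bd}. The Main Theorem removes both the bound on the Jacobian and the two-sided hypothesis. We do not settle the problem for arbitrary automorphisms.

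The main point (Section \ref{sec:local}) is that if $f$ is quasi-expanding, then near $J^*$ the set $J^-$ consists only of local unstable curves of points of $J^*$. If this failed, remote parts of an unstable manifold would accumulate on a set of bounded orbits which meets $J^*$ and obeys the local maximum principle. We exclude this by a theorem of Hurwitz type (Proposition \ref{prop:hurwitz}): if such a set touches a disk which is transversally expanded by the dynamics, then it contains that disk. When $\abs{\jac(f)}>1$ the transverse direction can be neutral, and an entropy argument is needed as well.

The passage from this local statement to $J=J^*$ (Section \ref{sec:global}) is short. It uses the density of stable manifolds in $J^+$ when $\abs{\jac(f)}\leq 1$, and the ergodic closing lemma of \cite{closing} otherwise. The result of \cite{saddle} is not used.

\section{Preliminaries}\label{sec:prel}

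We first fix notation and describe the unstable curves of a quasi-expanding map. We then prove the Hurwitz type statement and deal with dominated splittings.

\subsection{Notation and standard facts}\label{subs:facts}
Throughout, $f$ is a polynomial automorphism of $\cd$ of dynamical degree $d\geq 2$. The set of points with bounded orbit under $f^{\pm1}$ is $K^\pm$, and we put $J^\pm=\fr K^\pm$ and $K=K^+\cap K^-$. We write $D_r$ for the disk $\set{\abs{\zeta}<r}$ in $\cc$. Holomorphic disks in $\cd$ are embedded. A {\em continuum} is a compact connected set with more than one point. The following facts can be found in \cite{fm, bs1, bs2}.

\begin{enumerate}[(A)]
\item The Green functions $G^\pm$ are continuous, non-negative and plurisubharmonic (psh). They vanish exactly on $K^\pm$, are pluriharmonic elsewhere, and satisfy $G^\pm\circ f^{\pm1}=d\,G^\pm$. The function $\max(G^+,G^-)$ is proper. Thus the iterates $(f^{\pm n})_{n\geq 0}$ are uniformly bounded on compact subsets of $K^\pm$. By the Cauchy estimates, their derivatives along a holomorphic disk in $K^\pm$ are locally bounded.
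\item If $\abs{\jac(f)}<1$ then $K^-=J^-$. If $\abs{\jac(f)}=1$ then $\Int K^-=\Int K^+$. In both cases $J^+\cap K^-=J$.
\item If $p$ is a saddle point, then $W^s(p)$ and $W^u(p)$ are biholomorphic to $\cc$, and they are dense in $J^+$ and $J^-$ respectively.
\end{enumerate}

For a holomorphic map $\psi:\cc\to\cd$ we put $u_\psi=G^+\circ\psi$, and we let $\Sigma_\psi$ be the boundary of $\set{u_\psi=0}$ in $\cc$. This is also the support of the Laplacian of $u_\psi$. We need one more fact, from \cite[\S 9]{bls} and \cite[Lemma 5.1]{dl}.

\begin{enumerate}[(A)]\setcounter{enumi}{3}
\item The transverse homoclinic points of a saddle point $p$ form a dense subset of $J^*$. If $\psi$ uniformizes $W^u(p)$, their preimages under $\psi$ form a dense subset of $\Sigma_\psi$.
\end{enumerate}

\subsection{Quasi-expansion}\label{subs:qe}
In this paragraph $f$ is quasi-expanding. Neither this property \cite[Prop. 1.3]{bs8} nor our conclusions are affected by passing to an iterate, so we assume that $f$ has a saddle fixed point $p$.

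Call $\psi$ {\em normalized} if $u_\psi(0)=0$ and $\max_{\overline D_1}u_\psi=1$. If $b\in\Sigma_\psi$, the maximum of $u_\psi$ on $\overline D(b,r)$ increases continuously and strictly from $0$ to $\infty$ with $r$. So there is a unique $r(\psi,b)>0$ such that $\zeta\mapsto\psi(b+r(\psi,b)\zeta)$ is normalized, and it depends continuously on $(\psi,b)$.

Let $\Psi_0$ be the set of normalized uniformizations $\psi:\cc\to W^u(p)$ with $0\in\Sigma_\psi$. Let $\Psi$ be its closure for locally uniform convergence. It is shown in \cite[\S 1, Example 1, and \S 3]{bs8} that the definition of quasi-expansion is unchanged if the saddle points are replaced by the homoclinic points of $p$. Together with (D), this shows that {\em $\Psi$ is compact}. Every $\psi\in\Psi$ is normalized, hence non-constant, and takes its values in $J^-$.

The next lemma is essentially contained in \cite[\S\S 1--2]{bs8}. We prove it in the form that we need.

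\begin{lem}\label{lem:psi}
There are constants $1<\kappa\leq\Lambda$ such that every $\psi\in\Psi$ has the following properties.
\begin{enumerate}[(i)]
\item For $n\in\mathbb Z$ there are $\psi^{(n)}\in\Psi$ and $\lambda_n$ between $\kappa^n$ and $\Lambda^n$ with $f^n\circ\psi(\zeta)=\psi^{(n)}(\lambda_n\zeta)$.
\item If $b\in\Sigma_\psi$, then $\zeta\mapsto\psi(b+r(\psi,b)\zeta)$ belongs to $\Psi$. If moreover $\psi_k\to\psi$ in $\Psi$, there are $b_k\in\Sigma_{\psi_k}$ tending to $b$.
\item If $\varphi\in\Psi$ and $\psi(a)=\varphi(b)$, then the image under $\psi$ of any neighborhood of $a$ contains the image under $\varphi$ of some neighborhood of $b$.
\item $0\in\Sigma_\psi$ and $\Sigma_\psi=\psi\inv(J^*)$.
\end{enumerate}
In addition $J^*=\set{\psi(0),\ \psi\in\Psi}$.
\end{lem}

\begin{proof}
The last assertion follows from (D) and compactness.

For $\psi\in\Psi_0$, define $\lambda$ by $\max_{\abs{\zeta}\leq1/\lambda}u_\psi=1/d$. Then $\psi\mapsto f\circ\psi(\cdot/\lambda)$ is a bijection of $\Psi_0$. The functions $u_\psi$ are equicontinuous on $\overline D_1$, so $\lambda$ stays in a compact subset of $(1,\infty)$. Iterating and passing to the limit gives (i). It follows that $\max_{\abs{\zeta}\leq\kappa^{-n}}u_\psi\geq d^{-n}$ for $\psi\in\Psi$ and $n\geq0$, so $0\in\Sigma_\psi$.

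A locally uniform limit of harmonic functions is harmonic, which gives the second part of (ii). Taking $\psi_k\in\Psi_0$ and using the continuity of $r(\cdot,\cdot)$ gives the first part.

For (iii), consider the zero set $Z\subset\cd$ of $(s,t)\mapsto\psi(s)-\varphi(t)$, and suppose that $(a,b)$ is isolated in $Z$. Approximate $\psi$ and $\varphi$ by $\psi_k,\varphi_k\in\Psi_0$. Isolated zeros persist, so $\psi_k(a_k)=\varphi_k(b_k)$ for some $(a_k,b_k)\to(a,b)$. Since $\psi_k$ and $\varphi_k$ uniformize the same curve, $\psi_k(a_k+t)=\varphi_k(b_k+c_kt)$ for some $c_k\in\cc^*$ and all $t$. After exchanging the two maps if necessary and extracting, $c_k\to c\in\cc$. Then $(a+t,b+ct)\in Z$ for all $t$, a contradiction. So $Z$ contains a curve through $(a,b)$. As $\psi$ and $\varphi$ are non-constant, both coordinate projections are open on this curve, and (iii) follows.

Finally, $\psi(\Sigma_\psi)\subset J^*$ by (ii). Conversely, if $\psi(a)\in J^*$, write $\psi(a)=\varphi(0)$ with $\varphi\in\Psi$. Since $0\in\Sigma_\varphi$, (iii) shows that $a\in\Sigma_\psi$.
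\end{proof}

The role of the local unstable set of $J^*$ is played by
$$W_r=\set{\psi(\zeta),\ \psi\in\Psi,\ \abs{\zeta}\leq r},\qquad r>0.$$
These are compact subsets of $J^-$ which decrease to $J^*$ as $r\to0$. By Lemma \ref{lem:psi}(i),
\begin{equation}\label{eq:W}
f\inv(W_r)\subset W_{r/\kappa}\quad\text{and}\quad f(W_r)\subset W_{\Lambda r}.
\end{equation}

\begin{lem}\label{lem:gap}
For all $r,R>0$ there is a neighborhood $N$ of $J^*$ in $\cd$ such that $N\cap W_R\subset W_r$.
\end{lem}

\begin{proof}
Otherwise there are points $y_k=\psi_k(\zeta_k)\notin W_r$, with $\abs{\zeta_k}\leq R$, which converge to a point of $J^*$. We may assume that $\psi_k\to\psi$ and $\zeta_k\to b$. Then $b\in\Sigma_\psi$ by Lemma \ref{lem:psi}(iv). Choose $b_k\in\Sigma_{\psi_k}$ tending to $b$, and recenter $\psi_k$ at $b_k$ as in Lemma \ref{lem:psi}(ii). The new parameter of $y_k$ is $(\zeta_k-b_k)/r(\psi_k,b_k)$, which tends to $0$. Hence $y_k\in W_r$ for large $k$, a contradiction.
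\end{proof}

\subsection{Local maximum sets}
Here $f$ is arbitrary. A relatively closed subset $X$ of an open set $N\subset\cd$ is a {\em local maximum set} in $N$ if
$$w(x)\leq\max_{X\cap\fr U}w\qquad(\text{with }\max\emptyset=-\infty)$$
whenever $U\Subset N$ is open, $x\in X\cap U$, and $w$ is continuous and psh near $\overline U$. By a theorem of S\l odkowski \cite{slodkowski} (see also Wermer \cite{wermer}), $B\setminus X$ is then pseudoconvex for every ball $B\subset N$.

In general a local maximum set can meet a holomorphic disk in a proper subset with non-empty interior. The next proposition shows that transverse expansion prevents this. For $y\in K^\pm$ put
$$\chi^\pm(y)=\limsup_{n\to+\infty}\frac1n\log\norm{df^{\pm n}_y}.$$

\begin{prop}\label{prop:hurwitz}
Let $X\subset K$ be a local maximum set in $N$, and let $\Delta\subset N$ be a holomorphic disk. Assume either that $\Delta\subset K^-$ and $\chi^->0$ on $\Delta$, or that $\Delta\subset K^+$ and $\chi^+>0$ on $\Delta$. If $X$ meets $\Delta$, then $\Delta\subset X$.
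\end{prop}

\begin{proof}
By symmetry we treat the first case. Suppose that $\Gamma=X\cap\Delta$ is non-empty and different from $\Delta$. Near a boundary point of $\Gamma$ in $\Delta$, choose holomorphic coordinates $(x,h)$ in which $\Delta=\set{h=0}$. In the $x$-plane we can find a small disk $D(x_0,\rho)$, disjoint from $\Gamma$, whose closure meets $\Gamma$ in exactly one point. (Take a maximal disk in the complement of $\Gamma$ and shrink it towards a point of contact.) We take this point as the origin. Fix $s<\rho$ such that the closed bidisk $\overline D_s^2$ lies in the chart and in $N$. The function
$$w(x)=\log\frac{\rho}{\abs{x-x_0}}$$
is harmonic near $\overline D_s$, vanishes at $0$, and is negative on $\Gamma\setminus\set0$. So there is $a>0$ such that $w\leq-2a$ on $\Gamma\cap\fr D_s$.

Consider the holomorphic maps $Q_n$ and the continuous psh functions $v_n$ given by
$$Q_n(x,h)=\frac{f^{-n}(x,h)-f^{-n}(x,0)}{h},\qquad v_n=\frac1n\log^+\norm{Q_n}.$$
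For $(x,h)\in X\cap\overline D_s^2$, the backward orbits of $(x,h)$ and $(x,0)$ stay in a fixed ball, by (A). Let $L>1$ be a Lipschitz constant for $f\inv$ on this ball. Then, for some constant $C$,
\begin{equation}\label{eq:Q}
\norm{Q_n}\leq C\min\left(L^n,\abs{h}\inv\right)\quad\text{on }X\cap\overline D_s^2.
\end{equation}
At the origin $Q_n=df^{-n}(\fr/\fr h)$, while $df^{-n}(\fr/\fr x)$ is bounded, again by (A). Therefore
$$\limsup_{n\to\infty}v_n(0)=\chi^-(0)>0.$$

Put $t=a/\log L$ and $\eta=t\chi^-(0)/2$, and let $U=\set{(x,h)\in D_s^2,\ w(x)<\eta}$. This open set contains the origin. If $(x,0)\in X\cap\fr U$, then $w(x)\leq0<\eta$, so $\abs{x}=s$ and $w(x)\leq-2a$. By compactness there is $h_0>0$ such that $w\leq-a$ on $X\cap\fr U\cap\set{\abs{h}\leq h_0}$. On this set the first bound in \eqref{eq:Q} gives
$$w+tv_n\leq-a+t\log L+O(1/n)=O(1/n).$$
On the rest of $X\cap\fr U$ the second bound gives $w+tv_n\leq\eta+O(1/n)$. The local maximum property now yields $tv_n(0)\leq\eta+O(1/n)$. Hence $2\eta\leq\eta$, which is absurd.
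\end{proof}

\subsection{Dominated splittings}
A {\em dominated splitting} on $J^*$ is a continuous invariant decomposition $T\cd|_{J^*}=E\oplus F$ into complex line bundles such that, at every point, $\norm{df^n|_E}\leq C\theta^n\norm{df^n|_F}$ for $n\geq0$, with $\theta<1$. The following proposition reduces Corollary \ref{cor:main} to the Main Theorem. The use of Koebe's theorem in its proof is borrowed from \cite[\S 2.2]{bd}.

\begin{prop}\label{prop:dominated}
Assume that $f$ has a dominated splitting on $J^*$. Then $f$ is quasi-expanding if $\abs{\jac(f)}\geq1$, and quasi-contracting if $\abs{\jac(f)}\leq1$.
\end{prop}

\begin{proof}
By symmetry, assume that $\abs{\jac(f)}\geq1$. The product $\norm{df^n|_E}\norm{df^n|_F}$ is comparable to $\abs{\jac(f)}^n$, so $F$ is uniformly expanded. By the strong unstable manifold theorem \cite{hps}, for each saddle point $q$, the manifold $W^u(q)$ contains a graph of slope at most $1$ over a disk of fixed radius in $F(q)$, tangent to $F(q)$ at $q$. Let $\gamma_q:D_1\to W^u(q)$, with $\gamma_q(0)=q$, be its graph parameterization.

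There are constants $m,C>0$, independent of $q$, such that $G^+\circ\gamma_q\leq C$ on $D_1$ and $\max_{\overline D_{1/10}}G^+\circ\gamma_q\geq m$. Indeed, if the second bound failed, a limit of the $\gamma_q$ would give a disk in $K^+$ tangent to $F$ at a point of $J^*$, contradicting (A).

Put $M_q(r)=\max_{\overline D_r}G^+\circ\psi_q$. The function $\psi_q\inv\circ\gamma_q$ is univalent on $D_1$ and fixes $0$. Let $\rho$ be the modulus of its derivative at $0$. By Koebe's theorems its image contains $D_{\rho/4}$, and it maps $\overline D_{1/10}$ into $D_{\rho/8}$. Thus $M_q(\rho/8)\geq m$ and $M_q(\rho/4)\leq C$.

Fix $n$ with $d^nm\geq1$ and put $q'=f^n(q)$. There is $\lambda>0$ such that $M_{q'}(\lambda r)=d^nM_q(r)$ for all $r$. Since $M_{q'}(\lambda\rho/8)\geq1$, we have $\lambda\rho/8\geq1$, and therefore $M_{q'}(2)\leq d^nC$. Hence $M_{q'}(2)$ is bounded as $q'$ ranges over all saddle points. By \cite[Thm 1.2]{bs8} this is equivalent to quasi-expansion.
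\end{proof}

\section{Proof of the main theorem: the local structure of $J^-$}\label{sec:local}

Replacing $f$ by $f\inv$ if necessary, we assume from now on that $f$ is quasi-expanding, and we use the notation of \S\ref{subs:qe}. This section is devoted to the following result.

\begin{thm}\label{thm:local}
For every $r>0$, the set $W_r$ is a neighborhood of $J^*$ in $J^-$.
\end{thm}

By Lemma \ref{lem:gap}, the compact set
$$P=J^*\cap\overline{W^u(p)\setminus W_r}$$
does not depend on $r$. It then follows from \eqref{eq:W} that $f(P)=P$. Since $W^u(p)$ is dense in $J^-$ and $W_r$ is closed, the theorem amounts to saying that $P$ is empty. We suppose that it is not.

\begin{step}\label{step:X}
There are an open neighborhood $N$ of $J^*$ and a local maximum set $X\subset K$ in $N$ such that $X\cap J^*=P$.
\end{step}

\begin{proof}
By Lemma \ref{lem:gap}, choose $N$ open with $N\cap W_1\subset W_{1/2}$. Put
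$$Y=W^u(p)\setminus W_1,\qquad X=N\cap\overline Y\cap K^+.$$
Then $X$ is closed in $N$, $X\subset K$, and $X\cap J^*=P$.

Fix $\psi_0\in\Psi_0$. The set $\psi_0\inv(N\cap W_1)$ is closed in $\psi_0\inv(N)$. It is also open, by Lemma \ref{lem:psi}(iii) and the choice of $N$. So each connected component of $\psi_0\inv(N)$ is mapped either into $W_1$ or into $Y$. On a component of the second kind, $G^+\circ\psi_0$ is harmonic, because $\psi_0(\Sigma_{\psi_0})\subset J^*\subset W_1$.

Let $U\Subset N$ be open, let $w$ be continuous and psh near $\overline U$, and let $x\in X\cap U$. Choose points $y_k=\psi_0(\zeta_k)\in Y\cap U$ tending to $x$. Let $O_k$ be the component of $\psi_0\inv(U)$ containing $\zeta_k$. By the above, $\psi_0(\fr O_k)\subset Y\cap\fr U$, and for every $A>0$ the function $(w-AG^+)\circ\psi_0$ is subharmonic on $O_k$. It is bounded and continuous on $\overline{O_k}$. Since $\psi_0$ is unbounded, the complement of $O_k$ has non-empty interior, so the maximum principle applies even if $O_k$ is unbounded. We get
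$$w(y_k)-AG^+(y_k)\leq\max_{\overline Y\cap\fr U}(w-AG^+).$$
As $k\to\infty$ the left side tends to $w(x)$. As $A\to\infty$ the right side decreases to $\max_{X\cap\fr U}w$. Thus $X$ is a local maximum set.
\end{proof}

Fix $\psi\in\Psi$ with $\psi(0)\in P$, and $\varepsilon>0$ such that $\psi(\overline D_\varepsilon)$ is contained in a ball $B\subset N$. Put
$$S=\psi\inv(X)\cap D_\varepsilon.$$
This set is closed in $D_\varepsilon$ and contains $0$. It is not all of $D_\varepsilon$, because $u_\psi$ vanishes on $S$ and $0\in\Sigma_\psi$.

\begin{step}\label{step:continuum}
The boundary of $S$ in $D_\varepsilon$ contains a continuum $\Gamma$ on which $\psi'$ does not vanish.
\end{step}

\begin{proof}
We first show that $S$ contains a continuum. If not, there is an open set $O\Subset D_\varepsilon$ with $0\in O$ and $\fr O\cap S=\emptyset$. Let $\psi_k\in\Psi_0$ converge to $\psi$. For large $k$, $\psi_k(D_\varepsilon)$ is a holomorphic disk in $B\cap W^u(p)$. We have $\chi^->0$ on it, since backward orbits in $W^u(p)$ converge to the saddle point $p$. This disk is not contained in $K^+$, since $0\in\Sigma_{\psi_k}$. By Proposition \ref{prop:hurwitz} it is therefore disjoint from $X$.

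As $B\setminus X$ is pseudoconvex, the function $-\log\dist(\psi_k(\cdot),X\cup\fr B)$ is subharmonic on $D_\varepsilon$. On $\fr O$ it is bounded above independently of $k$, for large $k$. At $0$ it tends to $+\infty$, because $\psi(0)\in X$. This contradicts the maximum principle.

If $S$ has empty interior, it is equal to its boundary. Otherwise its boundary disconnects $D_\varepsilon$, which a totally disconnected closed subset cannot do. In both cases the boundary of $S$ contains a continuum. A suitable subcontinuum avoids the zeros of $\psi'$, which are isolated.
\end{proof}

For $\zeta\in\Gamma$, the map $\psi$ sends every small disk around $\zeta$ onto a holomorphic disk $\Delta\subset N\cap K^-$ such that
\begin{equation}\label{eq:touch}
\Delta\cap X\neq\emptyset\quad\text{and}\quad\Delta\not\subset X.
\end{equation}

\begin{step}\label{step:small}
Conclusion when $\abs{\jac(f)}\leq1$.
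\end{step}

Let $\Delta$ be one of these disks and let $y\in\Delta$. By Lemma \ref{lem:psi}(i) and the compactness of $\Psi$, the norm of $df^{-n}_y$ on $T_y\Delta$ is $O(\kappa^{-n})$. Since $\abs{\det df^{-n}_y}\geq1$, it follows that $\chi^-(y)\geq\log\kappa>0$. Then \eqref{eq:touch} contradicts Proposition \ref{prop:hurwitz}.

\begin{step}\label{step:large}
Conclusion when $\abs{\jac(f)}>1$.
\end{step}

In this case $\chi^+\geq\frac12\log\abs{\jac(f)}>0$ on all of $K^+$. By Proposition \ref{prop:hurwitz}, no disk satisfying \eqref{eq:touch} is contained in $K^+$. So $u_\psi$ vanishes on $\Gamma$, but does not vanish identically near any point of $\Gamma$. This means that $\Gamma\subset\Sigma_\psi$, hence $\psi(\Gamma)\subset X\cap J^*=P$. We now adapt an argument which is classical for expansive homeomorphisms (see \cite{kato}).

\begin{lem}\label{lem:entropy}
The restriction of $f$ to $P$ has positive topological entropy.
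\end{lem}

\begin{proof}
Call a {\em piece} any subset of $P$ of the form $\varphi(C)$, where $\varphi\in\Psi$ and $C\subset\cc$ is a continuum. We have just seen that pieces exist. By Lemma \ref{lem:psi}, the image of a piece under $f$ is a piece, and we may always recenter $\varphi$ so that $0\in C$.

There is $\delta>0$ such that $\diam\varphi(C)\geq4\delta$ whenever $\varphi\in\Psi$ and $C$ is a continuum containing $0$ and not contained in $D_1$. Otherwise, by compactness, some element of $\Psi$ would be constant on a continuum joining $0$ to $\fr D_1$. By Lemma \ref{lem:psi}(i), every piece thus has an iterate of diameter at least $4\delta$. Moreover, since $\Psi$ is equicontinuous at $0$, there is $m\geq1$ such that $f^m$ maps each piece of diameter at least $\delta$ onto a piece of diameter at least $4\delta$.

A piece $\varphi(C)$ of diameter at least $4\delta$ contains two pieces of diameter at least $\delta$ which are at distance at least $2\delta$ from each other. To see this, pick $\zeta_1,\zeta_2\in C$ with $\norm{\varphi(\zeta_1)-\varphi(\zeta_2)}\geq4\delta$. For $i=1,2$, the component of $\zeta_i$ in $\set{\zeta\in C,\ \norm{\varphi(\zeta)-\varphi(\zeta_i)}\leq\delta}$ contains a point where equality holds, and its image is the required piece.

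By induction we obtain, for every $k$, a set of $2^k$ points in $P$, any two of which are $2\delta$ apart at one of the times $m,2m,\ldots,km$. The entropy is therefore at least $(\log2)/m$.
\end{proof}

By the variational principle, $P$ carries an ergodic measure of positive entropy. By Ruelle's inequality for $f$ and $f\inv$, its Lyapunov exponents satisfy $\chi^s<0<\chi^u$. Their sum is $\log\abs{\jac(f)}$. Let $y\in P$ be a generic point and let $\Delta\subset N$ be a small disk around $y$ in its Pesin unstable manifold (see \cite[\S 2]{bls}). Then $\Delta\subset K^-$, and $f^{-n}$ contracts $\Delta$ at exponential rate $\chi^u$. Comparing with the Jacobian, we find that
$$\chi^-\geq\chi^u-\log\abs{\jac(f)}=-\chi^s>0\quad\text{on }\Delta.$$
Since $y\in X$, Proposition \ref{prop:hurwitz} gives $\Delta\subset X\subset K^+$. By (A), $df^n_y$ is then bounded on $T_y\Delta$ for $n\geq0$, which contradicts $\chi^u>0$. Theorem \ref{thm:local} is proved. \qed

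\section{Proof of the main theorem: the global argument}\label{sec:global}

Suppose that there is a point $x\in J\setminus J^*$, and choose $r>0$ such that $x\notin W_r$. By Theorem \ref{thm:local}, $J^*$ has a bounded open neighborhood $N$ with $\overline N\cap J^-\subset W_r$. Since $f\inv(W_r)\subset W_r$, the forward orbit of $x$ never meets $\overline N$.

Assume first that $\abs{\jac(f)}>1$. The closing lemma \cite[Thm 1.1]{closing} states that for a dissipative automorphism, every invariant probability measure supported on $J$ is supported on $J^*$. It applies to $f\inv$. But the $\omega$-limit set of $x$ is a compact invariant subset of $J\setminus N$, so it carries an invariant probability measure whose support is disjoint from $J^*$. This is a contradiction.

Assume now that $\abs{\jac(f)}\leq1$. We use the density of $W^s(p)$ in $J^+$, as in the study of chain recurrence in \cite{bs2}. Pick points $x_k\in W^s(p)$ tending to $x$, and let $n_k$ be the first time at which the forward orbit of $x_k$ enters $N$. Then $n_k\to\infty$, because the orbit of $x$ avoids $\overline N$. After extraction, $f^{n_k}(x_k)$ converges to a point $y\in\overline N\cap J^+$, and
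$$G^-(y)=\lim_{k\to\infty}d^{-n_k}G^-(x_k)=0.$$
By (B), $y\in J^-$, so $y\in W_r$. By \eqref{eq:W} there is $j\geq1$ such that $f^{-j}(y)\in N$. Then $f^{n_k-j}(x_k)\in N$ for large $k$, contrary to the definition of $n_k$. This proves the Main Theorem. \qed

\begin{rmk}
A quasi-hyperbolic map can be replaced by its inverse so that $\abs{\jac(f)}\leq1$. In that case neither Step \ref{step:large} nor the closing lemma is needed. This applies in particular when $J^*$ is hyperbolic \cite{bs8}, and gives a new proof of the theorem of \cite{saddle}, with no separate treatment of conservative maps. Step \ref{step:large} is what covers dissipative maps with a dominated splitting, which may have semi-parabolic points.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $W=\bigcup_{r>0}W_r=\bigcup_{\psi\in\Psi}\psi(\cc)$. This set is invariant. By Lemma \ref{lem:psi}(i), each point of $\psi(\cc)$ is backward asymptotic to $\psi(0)\in J^*$. It remains to show that $Z=J^-\setminus W$ is finite and is the set of attracting periodic points.

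By Theorem \ref{thm:local} and invariance, $W$ is open in $J^-$, so $Z$ is closed and invariant. Since $J=J^*\subset W$, we have $Z\cap K\subset\Int K^+$. The backward orbit of any point of $Z$ accumulates on $Z\cap K$, so this point lies in $\Int K^+$ as well. Hence $Z=Z\cap K$ is a compact subset of $J^-\cap\Int K^+$. If $\abs{\jac(f)}\geq1$, this last set is empty by (B) applied to $f\inv$, and there are no attracting periodic points.

Assume that $\abs{\jac(f)}<1$. Every attracting periodic point lies in $K^-=J^-$ and outside $W$, hence in $Z$. Conversely, $Z$ meets finitely many components of $\Int K^+$, and these are periodic and recurrent. By \cite[\S 5]{bs2}, such a component is either the basin of an attracting periodic point, or it retracts onto a disk or an annulus on which an iterate of $f$ acts as an irrational rotation. In the second case this surface lies in $J^-$, and none of its backward orbits converges to $J^*$. It would thus be a closed subset of the compact set $Z\cap\Omega$, where $\Omega$ is the component, which is impossible. Finally, the only non-empty compact invariant subset of the basin of an attracting cycle is the cycle itself. So $Z$ is a finite union of attracting cycles.
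\end{proof}

\begin{thebibliography}{[ABCD]}
\bibitem[BD]{bd} Bedford, Eric; Dujardin, Romain. {\em Topological and geometric hyperbolicity criteria for polynomial automorphisms of $\cd$.} Ergodic Theory Dynam. Systems 42 (2022). {\tt arXiv:2006.02088}.
\bibitem[BLS]{bls} Bedford, Eric; Lyubich, Mikhail; Smillie, John. {\em Polynomial diffeomorphisms of $\cd$. IV. The measure of maximal entropy and laminar currents.} Invent. Math. 112 (1993), 77--125.
\bibitem[BS1]{bs1} Bedford, Eric; Smillie, John. {\em Polynomial diffeomorphisms of $\cd$: currents, equilibrium measure and hyperbolicity.} Invent. Math. 103 (1991), 69--99.
\bibitem[BS2]{bs2} Bedford, Eric; Smillie, John. {\em Polynomial diffeomorphisms of $\cd$. II. Stable manifolds and recurrence.} J. Amer. Math. Soc. 4 (1991), 657--679.
\bibitem[BS8]{bs8} Bedford, Eric; Smillie, John. {\em Polynomial diffeomorphisms of $\cd$. VIII. Quasi-expansion.} Amer. J. Math. 124 (2002), 221--271.
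\bibitem[Du1]{closing} Dujardin, Romain. {\em A closing lemma for polynomial automorphisms of $\cd$.} Ast\'erisque 415 (2020). {\tt arXiv:1709.01378}.
\bibitem[Du2]{saddle} Dujardin, Romain. {\em Saddle hyperbolicity implies hyperbolicity for polynomial automorphisms of $\cd$.} Math. Res. Lett. 27 (2020). {\tt arXiv:1806.10917}.
\bibitem[DL]{dl} Dujardin, Romain; Lyubich, Mikhail. {\em Stability and bifurcations for dissipative polynomial automorphisms of $\cd$.} Invent. Math. 200 (2015), 439--511.
\bibitem[F]{fornaess} Forn\ae ss, John Erik. {\em The Julia set of H\'enon maps.} Math. Ann. 334 (2006), 457--464.
\bibitem[FM]{fm} Friedland, Shmuel; Milnor, John. {\em Dynamical properties of plane polynomial automorphisms.} Ergodic Theory Dynam. Systems 9 (1989), 67--99.
\bibitem[GP]{gp} Guerini, Lorenzo; Peters, Han. {\em Julia sets of complex H\'enon maps.} Internat. J. Math. 29 (2018). {\tt arXiv:1706.00220}.
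\bibitem[HPS]{hps} Hirsch, Morris; Pugh, Charles; Shub, Michael. {\em Invariant manifolds.} Lecture Notes in Math. 583, Springer, 1977.
\bibitem[K]{kato} Kato, Hisao. {\em Continuum-wise expansive homeomorphisms.} Canad. J. Math. 45 (1993), 576--598.
\bibitem[LP]{lp} Lyubich, Mikhail; Peters, Han. {\em Structure of partially hyperbolic H\'enon maps.} J. Eur. Math. Soc. 23 (2021). {\tt arXiv:1712.05823}.
\bibitem[S]{slodkowski} S\l odkowski, Zbigniew. {\em Analytic set-valued functions and spectra.} Math. Ann. 256 (1981), 363--386.
\bibitem[W]{wermer} Wermer, John. {\em Maximum modulus algebras and singularity sets.} Proc. Roy. Soc. Edinburgh Sect. A 86 (1980), 327--331.
\end{thebibliography}

\end{document}
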